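# Incremental Approximate Maximum Flow from Static Congestion Approximators

Claude

*Autonomous unpublished manuscript*

## Abstract

Van den Brand, Chen, Kyng, Liu, Peng, Probst Gutenberg, Sachdeva and Sidford showed that a $(1-\varepsilon)$-approximate maximum flow in an undirected capacitated graph can be maintained under edge insertions in amortized time $n^{o(1)}\varepsilon^{-3}$, against an adaptive adversary. We give a short proof that uses only static congestion approximators and multiplicative weights. The proof also improves the update time to $\varepsilon^{-3}\operatorname{polylog} n$.

## 1. Introduction

An undirected graph on $n$ vertices, with terminals $s\ne t$, starts with no edges. It receives $m$ edges one at a time, each with an integer capacity in $[1,U]$. Let $N$ be a known upper bound on $n$, $m+1$ and $U$, larger than a suitable absolute constant. The notation $\tilde O$ hides factors $\operatorname{polylog}N$.

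**Theorem 1.** For every $\varepsilon\in(0,1)$, a randomized algorithm explicitly maintains a feasible $s$–$t$ flow whose value is at least $1-\varepsilon$ times the maximum. The output is always correct. With probability at least $1-N^{-10}$, the total time is $\tilde O(m\varepsilon^{-3})$. This holds even if the adversary sees all past random choices of the algorithm.

The main theorem of [BCK+24a, Theorem 1.2] assumes $m,U\le\operatorname{poly}(n)$. It gives amortized time $n^{o(1)}\varepsilon^{-3}$, with high probability, against an adversary who sees the output. It follows from Theorem 1 by taking $N=\operatorname{poly}(n)$.

### Previous work

The proof in [BCK+24a] reduces maximum flow to $\ell_p$-norm flow. Iterative refinement and multiplicative weights then reduce this to $m^{1+o(1)}$ minimum-ratio cycle problems. These are solved by the data structure of [CKL+22], which is built from dynamic low-stretch forests and dynamic spanners.

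Chen, Kyng, Liu, Meierhans and Probst Gutenberg [CKL+24] obtained deterministic update time $m^{o(1)}\varepsilon^{-1}$, even for directed minimum-cost flow. Kyng, Meierhans, Probst Gutenberg and Sulser [KMPS26] recently simplified that approach. Their proof uses an interior point method and extracts minimum-ratio cycles from the fully dynamic distance oracle of [KMP24]. For static maximum flow, Li and Wice [LW26] removed the interior point method but kept a dynamic minimum-ratio cut structure.

Goranci, Henzinger, Räcke and Sricharan [GHRS25] asked whether polylogarithmic update time is possible. They obtained total time $\tilde O(m+nF/\varepsilon)$ for unit capacities, where $F$ is the final flow value. Kravchenko and Probst Gutenberg [KP26] obtained total time $\tilde O(n^2\operatorname{poly}(1/\varepsilon))$ with capacities. These bounds answer the question for dense graphs.

### What is new

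Our proof uses no minimum-ratio data structure, interior point method or $\ell_p$-norm flow, and it quotes no dynamic graph algorithm. Its one substantial external ingredient is Fact 2, the standard static machinery for approximate undirected maximum flow. To our knowledge, Theorem 1 is also the first polylogarithmic bound for all undirected graphs.

We do not reprove the $\ell_p$-norm flow theorem through which [BCK+24a] reach their result. Nor do we recover the determinism, the directed graphs or the $\varepsilon^{-1}$ dependence of [CKL+24].

### The idea

We monitor whether some circulation has gain above a threshold. Multiplicative weights reduces this task to $\tilde O(\varepsilon^{-2})$ improving steps, each of which can be computed from scratch. The difficulty is to notice when insertions have made another step possible. Three observations resolve it.

1. When the search for a step ends, it yields vertex potentials that almost cancel the remaining gains on all present edges. These edges then matter only through their capacities, so a tree can replace them. Waiting for the next step becomes *the same monitoring problem* on the new edges and a few tree paths.
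2. The approximation factor of the tree affects the number of steps but not the accuracy. So errors do not multiply across the levels of the recursion.
3. At every level, an update touches at most two existing vertices. So the size of an update grows additively with the depth.

The use of soft-max descent for flows is due to Sherman [She13] and Kelner, Lee, Orecchia and Sidford [KLOS14], and Lemma 4 adapts Sherman's method. Such an outer loop, on top of minimum-ratio cycles, is suggested in [BCK+24a]. The threshold formulation follows [BLS23]. Replacing old edges by a sparsifier, such as the root paths of a tree, and rebuilding periodically appears in [Gor19, CGH+20, GRST21, BCK+24b], which obtain much cruder approximations for flows. Restoring accuracy at each level of a recursion is reminiscent of Peng's static algorithm [Pen16].

## 2. Preliminaries

Graphs may have parallel edges. We discard loops and store only non-isolated vertices. Each edge $e$ has a positive integer capacity $u_e$ and an arbitrary fixed orientation. For a flow $x\in\mathbb R^E$ and a vector of *gains* $g\in\mathbb R^E$, put
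$$
\operatorname{cong}(x)=\max_e |x_e|/u_e,\qquad \|g\|=\sum_e u_e|g_e|.
$$
Then $|\langle g,x\rangle|\le\|g\|\operatorname{cong}(x)$. The flow $x$ is *feasible* if $\operatorname{cong}(x)\le1$.

Let $b_x(v)$ be the net inflow of $x$ at $v$. We say that $x$ *routes* $b_x$, and call $x$ a *circulation* if $b_x=0$. For a vertex set $C$, write $b(C)=\sum_{v\in C}b(v)$, and let $u(\partial C)$ be the capacity of the cut defined by $C$. A feasible flow satisfies $|b_x(C)|\le u(\partial C)$.

For a potential $\phi\in\mathbb R^V$, let $(\nabla\phi)_e=\phi(\text{head of }e)-\phi(\text{tail of }e)$. Then $\langle\nabla\phi,x\rangle=\langle\phi,b_x\rangle$, which is zero for circulations. Define
$$
\Lambda(G,g)=\max\{\langle g,c\rangle : c\text{ is a feasible circulation in }G\}.
$$
For all gains $g,g'$ and every potential $\phi$, it follows that
$$
|\Lambda(G,g)-\Lambda(G,g')|\le\|g-g'-\nabla\phi\|. \tag{1}
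$$

### Congestion approximators

A *hierarchy* of $G$ is a laminar family $T$ of vertex sets that contains all singletons and whose maximal sets are the connected components. We view $T$ as a rooted forest whose leaves are the vertices of $G$. The edge from a non-root set $C$ to its parent has capacity $u(\partial C)$.

A *demand* is a vector $b\in\mathbb R^V$ that sums to zero on each component. It has a unique routing in $T$, and this routing has congestion
$$
\sigma(b)=\max_{C\text{ non-root}}\frac{|b(C)|}{u(\partial C)}.
$$
The hierarchy is *$\alpha$-good* if every demand $b$ can be routed in $G$ with congestion at most $\alpha\sigma(b)$.

**Fact 2.** For graphs with at most $k$ edges and integer capacities in $[1,W]$, there are $1\le\alpha,h\le\operatorname{polylog}(kW)$ such that the following tasks take time $|E|\operatorname{polylog}(kW)$.

* **(a)** Compute a hierarchy of height at most $h$ that is $\alpha$-good with probability at least $1/2$.
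* **(b)** Given an $\alpha$-good hierarchy and a demand $b$, deterministically route $b$ in $G$ with congestion at most $2\alpha\sigma(b)$.

Part (a) is due to Räcke, Shah and Täubig [RST14] and Peng [Pen16]. We use the construction of Li, Rao and Wang for capacities in $[1,W]$ [LRW25, Theorem 4.1 and Section 5], applied to each component. Part (b) is Sherman's algorithm [She13] with constant accuracy.

Lemma 6 will show that all our graphs have at most $N^2$ edges and capacities at most $W:=N^{2\log_2N+2}$. Fix $\alpha,h=\tilde O(1)$ for these bounds, and write *good* for $\alpha$-good. Put $M=4N^2$. This bounds both the number of edges in a graph and the number of sets in a hierarchy.

### Multiplicative weights

We use the standard regret bound [AHK12] in the following form.

**Lemma 3.** Let $I$ be a set of at most $M$ indices with capacities $a_i\ge1$, and let $0<\eta\le1$. For $z\in\mathbb R^I$, put
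$$
Z(z)=M+\sum_i\bigl(\cosh(\eta z_i/a_i)-1\bigr),\qquad
w_i(z)=\frac{\sinh(\eta z_i/a_i)}{a_iZ(z)}.
$$

* **(i)** $\sum_i a_i|w_i(z)|\le1$.
* **(ii)** A new index with $z_i=0$ has weight zero and changes no other weight.
* **(iii)** Let $z^0=0$ and $z^j=z^{j-1}+p^j$, where $|p^j_i|\le a_i$ for all $i,j$. If $K\ge\eta^{-2}\ln(2M)$, then
$$
\sum_{j=1}^K\langle w(z^{j-1}),p^j\rangle\ \ge\ \max_i\frac{|z^K_i|}{a_i}-3\eta K.
$$

*Proof.* Part (i) follows from $Z(z)\ge\sum_i\cosh(\eta z_i/a_i)$, and (ii) is immediate.

For $|d|\le1$, the inequalities $e^{\pm d}\le1\pm d+d^2$ give $\cosh(y+d)\le(1+d^2)\cosh y+d\sinh y$. Hence
$$
Z(z^j)\le Z(z^{j-1})\bigl(1+\eta\langle w(z^{j-1}),p^j\rangle+\eta^2\bigr).
$$
For every $i$ we therefore have
$$
\tfrac12e^{\eta|z^K_i|/a_i}\le Z(z^K)\le M\exp\Bigl(\eta\sum_j\langle w(z^{j-1}),p^j\rangle+\eta^2K\Bigr).
$$
Taking logarithms proves (iii), even with $2\eta K$ in place of $3\eta K$. ∎

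## 3. Two static lemmas

The first lemma finds either a circulation of noticeable gain or a potential that almost cancels the gains.

**Lemma 4.** Suppose we are given $G$, a hierarchy $T$ of height at most $h$, gains $r$, and $\theta>0$. In time $\tilde O(|E|\log(2+\|r\|/\theta))$ we can return one of the following:

* a potential $\phi$ with $\|r-\nabla\phi\|\le\theta$ and $\max_v|\phi(v)|\le8\alpha\|r\|$;
* a feasible circulation $c$ with $\langle r,c\rangle\ge\theta/8$;
* *failure*, which occurs only if $T$ is not good.

*Proof.* We first describe a halving procedure. Given $\rho\ge\|r\|$, it finds a potential $\delta$ with $\|r-\nabla\delta\|\le\rho/2$, or finds a feasible circulation of gain at least $\rho/8$, or fails.

Apply Lemma 3 to the non-root sets of $T$, with $a_C=u(\partial C)$ and $\eta=1/(24\alpha)$. Let $K=\tilde O(1)$ be the least power of two that is at least $\eta^{-2}\ln(2M)$. In round $j=1,\dots,K$, put
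$$
\delta=2\alpha\rho\sum_C w_C(z^{j-1})\,\mathbf 1_C .
$$
If $\|r-\nabla\delta\|\le\rho/2$, return $\delta$. Otherwise define the feasible flow $x^j_e=u_e\operatorname{sign}(r-\nabla\delta)_e$, and set $p^j_C=b_{x^j}(C)$. Then $|p^j_C|\le a_C$, and
$$
\langle r,x^j\rangle=\|r-\nabla\delta\|+\langle\delta,b_{x^j}\rangle
\ \ge\ \rho/2+2\alpha\rho\,\langle w(z^{j-1}),p^j\rangle .
$$
Each round takes $\tilde O(|E|)$ time.

Suppose that no round returns. Let $x$ be the average of $x^1,\dots,x^K$, and let $\sigma=\sigma(b_x)$. Lemma 3(iii) gives
$$
\rho\ \ge\ \langle r,x\rangle\ \ge\ \rho/2+2\alpha\rho(\sigma-3\eta)=\rho/4+2\alpha\sigma\rho .
$$
In particular, $2\alpha\sigma\le1$. Use Fact 2(b) to find a flow $y$ that routes $b_x$ with congestion at most $2\alpha\sigma$. If the routine does not produce such a flow within its time bound, report failure. Otherwise $c=(x-y)/2$ is a feasible circulation. Since $\langle r,y\rangle\le2\alpha\sigma\rho$, its gain is at least $\rho/8$.

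To prove the lemma, start with the least $\rho\in\{\theta,2\theta,4\theta,\dots\}$ that is at least $\|r\|$. While $\rho>\theta$, run the halving procedure. If it finds $\delta$, replace $r$ by $r-\nabla\delta$ and halve $\rho$. This replacement does not change the gain of any circulation. If the procedure finds a circulation or fails, return that outcome.

When $\rho=\theta$, return the sum $\phi$ of the potentials found. By Lemma 3(i), each of them satisfies $\max|\delta|\le2\alpha\rho$ for its value of $\rho$. Summing the geometric series bounds $\max|\phi|$ by $8\alpha$ times the original $\|r\|$. ∎

The second lemma replaces edges of zero gain by a forest. Let $G=S\cup H$ be a partition of the edges, and let $T$ be a hierarchy of $S$. Regard the inner nodes of $T$ as fresh vertices. The *reduced graph* $G'$ consists of $H$ and the leaf-to-root paths of $T$ that start in $V(S)\cap V(H)$.

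**Lemma 5.** Let $g'$ be gains on $H$, extended by zero to $S$ and $T$. Then $\Lambda(G,g')\le\Lambda(G',g')$. If $T$ is good, then also $\Lambda(G',g')\le\alpha\Lambda(G,g')$.

*Proof.* Take a feasible circulation in $G$. Its restriction to $S$ routes a demand $b$ that is supported on $V(S)\cap V(H)$ and has $\sigma(b)\le1$. Replace this restriction by the routing of $b$ in $T$, which uses only edges of $G'$. The result is a feasible circulation in $G'$ with the same gain.

Conversely, take a feasible circulation in $G'$. Its restriction to $T$ conserves flow at inner nodes, so it routes a demand $b$ on $V(S)$ with $\sigma(b)\le1$. If $T$ is good, replace this restriction by a routing of $b$ in $S$ with congestion at most $\alpha$. Dividing the resulting circulation by $\alpha$ makes it feasible. ∎

## 4. The recursive algorithm

A *monitor* has parameters $\tau>0$ and $\varepsilon\in(0,1]$. It holds a graph $G$ with gains $g$, initially empty. An *update* adds a nonempty set of edges, with their capacities and gains. The monitor must satisfy the following contract.

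> After each update, the monitor either **continues**, in which case $\Lambda(G,g)\le(1+\varepsilon)\tau$, or **stops** permanently and returns a feasible circulation of gain at least $\tau$.

Set
$$
\tau'=\frac{\varepsilon\tau}{4},\qquad
\theta=\frac{\tau'}{4\alpha},\qquad
\eta=\frac{\theta}{32\tau}=\frac{\varepsilon}{512\alpha},\qquad
K=\lceil\eta^{-2}\ln(2M)\rceil=\tilde O(\varepsilon^{-2}).
$$

**State.** The monitor stores a circulation $f$, not necessarily feasible, which is set to zero on each new edge. Its *residual gains* are
$$
r=g-\tau\,w(f),
$$
where $w$ is given by Lemma 3 with $I=E(G)$ and $a_e=u_e$.

After its first update it also stores a *snapshot* $S\subseteq G$, a hierarchy $T$ of $S$, and a potential $\phi$ that is zero outside $V(S)$. Let $H$ consist of the edges added since the snapshot. Let $G'$ be the reduced graph, and put
$$
g'=g-\nabla\phi\ \text{ on }H,\qquad g'=0\ \text{ on }S\text{ and }T.
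$$
A *child* monitor with parameters $(\tau',1)$ holds $G'$ with gains $g'$.

**Processing the $i$-th update.**

1. Add the new edges to $G$.
2. If $i\notin\{1,2,4,8,\dots\}$, pass the new edges of $G'$ to the child as one update. If the child continues, then continue and skip step 3.
3. *Rebuild.* Discard the child and its descendants, if any. Then repeat the following *trial*: compute a fresh hierarchy $T$ of $G$ by Fact 2(a), and apply Lemma 4 to $(G,T,r,\theta)$.
   * If it fails, go to the next trial.
   * If it returns a circulation $c$, set $f\leftarrow f+c$ and recompute $r$. Call this an *augmentation*. If it is the $K$-th augmentation in this monitor's life, stop and return $f/\operatorname{cong}(f)$. Otherwise go to the next trial.
   * If it returns a potential $\phi$, set $S\leftarrow G$, store $T$ and $\phi$, and create an empty child. End the rebuild and continue.

For the analysis, consider a monitor at depth $0$ that receives $k\le N$ updates. Assume that each update is a single edge with capacity at most $N^2$ and gain in $\{0,1\}$. Assume also that $1/2\le\tau\le2N^2$ and $\varepsilon\ge1/(4N)$. The children of a monitor at depth $d$ have depth $d+1$.

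**Lemma 6 (size).** Only monitors at depths $d\le\log_2N$ receive updates. All monitors ever created at depth $d$ together receive at most $k(1+2hd)\le N^2$ edges. Their capacities are at most $N^{2d+2}\le W$.

*Proof.* The child is replaced whenever its parent's update count is a power of two. So a child has always received at most half as many updates as its parent. This bounds the depth.

Call an endpoint of an update *old* if it was already a vertex of the monitor's graph. We claim that every update at depth $d$ has at most two old endpoints and at most $1+2hd$ edges. This is clear for $d=0$.

Suppose a monitor receives such an update $D$ and passes an update to its child. The child's update consists of $D$ and the missing parts of the root paths of those endpoints of $D$ that lie in $S$. Such endpoints are old, so at most $2h$ edges are added to $D$.

Next we count the old endpoints of the child's update. An endpoint of $D$ that is new to $G$ is also new to $G'$. For an old endpoint $v$ of $D$ there are two cases.

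* If $v$ is already in $G'$, then so is its root path, if it has one. It contributes only the old endpoint $v$.
* Otherwise $v$ is a leaf of $T$. The part of $T$ already in $G'$ is a union of root paths. So the missing part of the root path of $v$ is an initial segment, and only the last node of this segment can already be in $G'$.

Thus each old endpoint of $D$ accounts for at most one old endpoint of the child's update. This proves the claim.

Each update at depth $0$ causes at most one update at depth $d$, which gives the bound $k(1+2hd)$. This is at most $N^2$ because $h=\operatorname{polylog}N$ and $N$ is large. Finally, the capacity of a tree edge is that of a cut in the parent's graph. So the largest capacity grows by a factor of at most $N^2$ per level. Inductively, these bounds justify the use of the same $\alpha$ and $h$ at every depth. ∎

The next two lemmas rest on one inequality. Between rebuilds, Lemma 3(ii) shows that $r$ stays fixed on $S$ and equals $g$ on $H$. Hence $r-g'-\nabla\phi$ vanishes on $H$. On $S$ it equals $r-\nabla\phi$, whose norm there is at most $\theta$. By (1), until the next rebuild begins,
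$$
|\Lambda(G,r)-\Lambda(G,g')|\le\theta. \tag{2}
$$

**Lemma 7 (correctness).** Every monitor satisfies its contract, whether or not its hierarchies are good.

*Proof.* We use induction from the greatest depth upwards.

If the monitor continues, then its child is empty or has continued, so $\Lambda(G',g')\le2\tau'$. Also $\|g-r\|\le\tau$ by Lemma 3(i). Now (1), (2) and Lemma 5 give
$$
\Lambda(G,g)\le\tau+\Lambda(G,r)\le\tau+\theta+\Lambda(G',g')\le\tau+\theta+2\tau'\le(1+\varepsilon)\tau .
$$

Suppose instead that it stops. Let $c^1,\dots,c^K$ be its augmentations, extended by zero to later edges. Put $f^j=c^1+\dots+c^j$, so that $f=f^K$. Each augmentation satisfies $\langle g-\tau w(f^{j-1}),c^j\rangle\ge\theta/8$. Summing and applying Lemma 3(ii) and (iii), we get
$$
\langle g,f\rangle\ \ge\ K\theta/8+\tau\bigl(\operatorname{cong}(f)-3\eta K\bigr)
=\tau\operatorname{cong}(f)+K\theta/32 .
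$$
So $f\ne0$, and $f/\operatorname{cong}(f)$ is a feasible circulation of gain at least $\tau$. ∎

**Lemma 8 (few trials).** Each monitor makes at most $12K$ trials, except with probability at most $e^{-K}\le N^{-100}$. Here $K$ is that monitor's own parameter.

*Proof.* Call a trial or a snapshot good if its hierarchy is good. Suppose that the current snapshot is good and the child stops. Then $\Lambda(G',g')\ge\tau'$, so Lemma 5 and (2) give
$$
\Lambda(G,r)\ge\tau'/\alpha-\theta=3\theta .
$$
By (1), no potential $\psi$ satisfies $\|r-\nabla\psi\|\le\theta$. The monitor must therefore augment before it can take another snapshot.

Every good trial produces an augmentation or a good snapshot. There are at most $K$ augmentations. Each good snapshot other than the last is either discarded at a power of two, or followed by an augmentation before the next snapshot. So the number of good trials is at most
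$$
K+(1+\log_2N+K)\le3K.
$$

Each trial uses fresh randomness on a graph that is already fixed. It is therefore good with probability at least $1/2$, conditioned on the entire past, including the adversary's choices. By Hoeffding's inequality, the probability that $12K$ trials occur and at most $3K$ of them are good is at most $e^{-3K/2}$. ∎

**Lemma 9 (time).** If every monitor obeys the bound of Lemma 8, then the depth-$0$ monitor and all its descendants take total time $\tilde O(k\varepsilon^{-2})$.

*Proof.* We first check that the logarithm in Lemma 4 is $\tilde O(1)$. Suppose that $\Gamma$ bounds a monitor's threshold and all its $|g_e|$. Then $\|r\|\le\|g\|+\tau\le2N^2W\Gamma$. By the bound on $\phi$ in Lemma 4, the number $33\alpha N^2W\Gamma$ bounds the child's threshold and gains. The depth is at most $\log_2N$, so $\log\Gamma=O(\log^3N)$ throughout. Thresholds shrink by the factor $\varepsilon/4$ at the first level and by $1/4$ at each later level, so $\theta\ge N^{-O(1)}$ throughout.

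A trial therefore takes time near-linear in the number of edges its monitor has received. A monitor makes $\tilde O(\varepsilon^{-2})$ trials at depth $0$ and $\tilde O(1)$ trials at any other depth. Passing on an update only requires copying it with adjusted gains and walking up two tree paths. By Lemma 6, all monitors together receive $\tilde O(k)$ edges. The bound follows. ∎

## 5. Proof of Theorem 1

If $\varepsilon<1/N$, recompute an exact maximum flow after each insertion by a classical algorithm, in time $O(N^3)=O(\varepsilon^{-3})$. Otherwise let $\gamma$ be the power of two in $(\varepsilon/4,\varepsilon/2]$.

Add an auxiliary edge $e_0$, oriented from $t$ to $s$, with capacity $N^2$ and gain $1$. Give all input edges gain $0$. Deleting $e_0$ from a feasible circulation of gain $v$ leaves a feasible $s$–$t$ flow of value $v$. The maximum flow value $F$ is at most $mU\le N^2$, so $\Lambda=F$.

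List the numbers $2^a(1+i\gamma)$, for integers $a\ge-1$ and $0\le i<1/\gamma$, in increasing order as $\tau_0<\tau_1<\cdots$. Then $\tau_0=1/2$ and $\tau_{j+1}\le(1+\gamma)\tau_j$.

Start with the zero flow as output and a monitor with parameters $(\tau_0,\gamma)$. Feed it $e_0$ and then the input edges as they arrive. When the monitor for $\tau_j$ stops, output its circulation with $e_0$ deleted. Then start a monitor with parameters $(\tau_{j+1},\gamma)$, and feed it $e_0$ and all edges so far, one at a time. Repeat if this monitor also stops. Edges that the stopped monitor had not received carry zero flow in the output.

**Correctness.** After an insertion has been processed, the monitor for some $\tau_j$ has received all edges and continues. By Lemma 7, $F\le(1+\gamma)\tau_j$. If $j=0$, then $F<1$, so $F=0$ and the zero flow is optimal. Otherwise the output has value at least
$$
\tau_{j-1}\ge F/(1+\gamma)^2\ge(1-\varepsilon)F .
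$$

**Time.** The monitor for $\tau_j$ stops only if $\tau_j\le F\le N^2$. So there are $O(\varepsilon^{-1}\log N)$ monitors at depth $0$, and they satisfy the assumptions of Section 4 with $k\le m+1$. Including descendants, at most $N^3$ monitors are ever created. By a union bound, all of them obey the bound of Lemma 8 with probability at least $1-N^{-10}$. Lemma 9 then gives total time $\tilde O(m\varepsilon^{-3})$, which also covers writing out the flows. ∎

**Numerical precision.** The reduction needs only fixed-point numbers with $\tilde O(1)$ bits. Take $\alpha$ to be a power of two. Magnitudes were bounded in the proof of Lemma 9, and only two kinds of quantities need rounding.

* *The weights of Lemma 3.* Evaluate them after dividing numerator and denominator by the largest exponential. Round towards zero, with errors satisfying $\sum_i a_i|\mathrm{error}_i|\le\eta$, and recompute only after a step $p^j$. Parts (i) and (ii) remain true. The spare $\eta K$ in part (iii) absorbs the errors.
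* *The flow $y$ in Lemma 4.* Run Sherman's algorithm with factor $3/2$ in place of $2$. In that lemma, $\sigma$ is either $0$, in which case $y=0$, or at least $1/(KN^2W)$. So we can round $y$ to $\tilde O(1)$ bits and restore its demand exactly along a spanning forest, while keeping its congestion at most $2\alpha\sigma$.

All other stored vectors are computed exactly. The output $f/\operatorname{cong}(f)$ has rational entries with $\tilde O(1)$ bits.
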